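\documentclass[reqno]{amsart}
\usepackage{amssymb,a4wide,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\db}{\bar\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Monotonicity-based reconstruction without definiteness]{Monotonicity-based reconstruction of inclusions without a definiteness condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
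The monotonicity method finds the outer shape of a conductivity perturbation by comparing the measured Neumann-to-Dirichlet map with those of perfectly insulating and perfectly conducting test inclusions. Existing proofs require the perturbation to have one sign near suitable points on the boundary of its support. We remove this condition. In the plane, the background and the perturbation may be merely bounded and measurable, and extreme inclusions are allowed. The proof also shows that a bounded measurable planar conductivity is determined by measurements on an arbitrary boundary arc. In higher dimensions we remove the condition when the background is constant and the conductivity is Lipschitz continuous near the outer boundary of the inclusion.
\end{abstract}
\maketitle

\noindent Keywords: electrical impedance tomography, monotonicity method, indefinite inclusions, partial data.

\noindent 2020 Mathematics Subject Classification: 35R30, 35R05, 30C62.

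\section{Introduction}

In \emph{electrical impedance tomography} one seeks the conductivity $\gamma$ of a body from currents and voltages on a part of its surface. The idealized data is the local \emph{Neumann-to-Dirichlet} (ND) map $\Lambda(\gamma)$, and recovering $\gamma$ from it is Calder\'on's problem. \emph{Inclusion detection} asks for less: given a background $\gamma_0$, find the outer shape of $D=\supp(\gamma-\gamma_0)$.

The \emph{monotonicity method} \cite{TR,HU} does this by testing operator inequalities. Let $\Lambda_0(C)$ and $\Lambda_\infty(C)$ be the ND maps obtained by making a test set $C$ perfectly insulating and perfectly conducting, respectively. Candiani, Dard\'e, Garde and Hyv\"onen \cite[Theorem~3.7]{CDGH} proved that
\begin{equation}\label{eq:test}
D\subseteq C\qquad\text{if and only if}\qquad \Lambda_0(C)\geq\Lambda(\gamma)\geq\Lambda_\infty(C),
\end{equation}
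even when $\gamma$ takes the values $0$ and $\infty$. They assume that $\partial D$ is Lipschitz, that $\gamma$ is bounded away from $\gamma_0$ in $D$, and that $\gamma-\gamma_0$ has one sign near each point of a dense subset of $\partial D$. Garde and Hyv\"onen \cite{GH} allowed $\gamma$ to approach $\gamma_0$ at $\partial D$ and to be a Muckenhoupt weight inside $D$. Anisotropic and complex inclusions are treated in \cite{GJZ}. These works, like \cite{HU}, keep a \emph{definiteness condition} at $\partial D$. The reason is that they use localized potentials \cite{Geb}, which concentrate energy in a region and are only informative if $\gamma-\gamma_0$ has a sign there.

We prove \eqref{eq:test} with no definiteness condition. In the plane the result holds for all bounded measurable conductivities, with or without extreme inclusions. In dimension $d\geq3$ it holds for a constant background if $\gamma$ is Lipschitz continuous near the outer boundary of $D$.

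The planar proof also gives uniqueness in Calder\'on's problem for bounded measurable conductivities from the ND map on one arc, which to our knowledge is new. Uniqueness was known for such conductivities from full data \cite{AP}, and from the local ND and Dirichlet-to-Neumann maps taken together \cite{ALP}. For smooth conductivities, the local Dirichlet-to-Neumann map alone was known to suffice \cite{IUY}.

Both proofs start at a point where a ball touches $D$ from outside. There the inequalities in \eqref{eq:test} yield an operator that transfers local solutions for $\gamma_0$ to local solutions for $\gamma$, and we show that this operator is the identity. Continuing equality of coefficients by such a transfer is the scheme of the preprint \cite{OA1}, which treats smooth metrics with equal local data in dimension $d\geq3$. Our higher-dimensional argument also borrows from \cite{OA1} the use of shrinking radii and of operators that raise and lower the degree of spherical harmonics. In the plane the main new step is that the transfer preserves the absence of zeros. We then conclude with the exponentially growing solutions of Astala and P\"aiv\"arinta and a variant of their degree argument \cite{AP}, in the spirit of the Gleason--Kahane--\.Zelazko theorem. We also use reflection as in \cite{ALP} and quantitative Runge approximation as in \cite{RS}.

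Section~\ref{sec:model} introduces the forward problem and Section~\ref{sec:main} states the results. Section~\ref{sec:mono} reduces \eqref{eq:test} to two local uniqueness theorems, which are proved in Sections~\ref{sec:plane} and~\ref{sec:space}.

\subsection{Notational remarks}
We write $L^\infty_+$ for the bounded measurable functions with positive essential infimum. Supports are essential supports. The ball $cB$ has the same center as $B$ and $c$ times its radius. The letter $K$ stands for a positive constant that may change from line to line.

\section{The continuum model}\label{sec:model}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded Lipschitz domain with $\R^d\setminus\ol\Omega$ connected, and let $\Gamma\subseteq\partial\Omega$ be nonempty and relatively open. Let $L^2_\diamond(\Gamma)$ be the space of real mean-free functions on $\Gamma$, with inner product $\inner{\cdot,\cdot}$. For a measurable $\gamma:\Omega\to[0,\infty]$ and $f\in L^2_\diamond(\Gamma)$, put
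\begin{equation}\label{eq:q}
q_\gamma(f):=\sup_{v\in H^1(\Omega)}\Big(2\inner{f,v}-\int_\Omega\gamma|\nabla v|^2\Big),
\end{equation}
where $\infty\cdot0=0$.

If $\gamma$ is bounded away from zero near $\partial\Omega$, then $v\mapsto\inner{f,v}$ is continuous in the energy seminorm. Its Riesz representative in the completion of the finite-energy functions is the potential $u_f^\gamma$. This is an ordinary weak solution of $\nabla\cdot(\gamma\nabla u)=0$ wherever $\gamma$ is locally in $L^\infty_+$. Moreover, $q_\gamma(f)=\inner{\Lambda(\gamma)f,f}$ for a bounded self-adjoint operator $\Lambda(\gamma)$. For the conductivities of \cite{CDGH} this is the ND map used there, because $H^1$ functions extend into Lipschitz insulators. By \eqref{eq:q},
\begin{equation}\label{eq:mono}
\gamma\leq\gamma'\quad\text{implies}\quad\Lambda(\gamma)\geq\Lambda(\gamma').
\end{equation}

Fix $\gamma_0\in L^\infty_+(\Omega)$ and write $u_f:=u_f^{\gamma_0}$. Let $\mathcal A$ be the family of sets $C\subset\Omega$ that are closures of open sets and have Lipschitz boundary and connected complement. The maps $\Lambda_0(C)$ and $\Lambda_\infty(C)$ belong to the conductivities that equal $\gamma_0$ outside $C$ and equal $0$ and $\infty$, respectively, in $C$. We say that $C$ \emph{passes the test} if $\Lambda_0(C)\geq\Lambda(\gamma)\geq\Lambda_\infty(C)$.

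\begin{lemma}\label{lem:bound}
If $C\in\mathcal A$ passes the test, then
\begin{equation}\label{eq:bound}
|q_\gamma(f)-q_{\gamma_0}(f)|\leq K\int_C|\nabla u_f|^2,\qquad f\in L^2_\diamond(\Gamma).
\end{equation}
\end{lemma}
\begin{proof}
Write $v=u_f+w$ in \eqref{eq:q}. For $\gamma_0$ the functional equals $q_{\gamma_0}(f)-\int_\Omega\gamma_0|\nabla w|^2$. By Sobolev extension and the Poincar\'e inequality on each component of $C$, there is $w$ with $\nabla w=-\nabla u_f$ in $C$ and $\norm{\nabla w}_{L^2(\Omega)}\leq K\norm{\nabla u_f}_{L^2(C)}$. This gives the required lower bound for $\Lambda_\infty(C)$.

For $\Lambda_0(C)$ the functional equals
\[
q_{\gamma_0}(f)-\int_{\Omega\setminus C}\gamma_0|\nabla w|^2+\int_C\gamma_0\big(|\nabla u_f|^2+2\nabla u_f\cdot\nabla w\big).
\]
It depends only on $w|_{\Omega\setminus C}$, so we may assume $\norm{\nabla w}_{L^2(C)}\leq K\norm{\nabla w}_{L^2(\Omega\setminus C)}$. Young's inequality gives the upper bound.
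\end{proof}

\section{Main results}\label{sec:main}

Let $D:=\supp(\gamma-\gamma_0)\subseteq\ol\Omega$. Its \emph{outer shape} $D^\bullet$ is the complement of the unbounded component of $\R^d\setminus D$.

\begin{definition}\label{def:adm}
We call $\gamma$ \emph{regular} in an open set $N$ if $d=2$ and $\gamma\in L^\infty_+(N)$, or if $d\geq3$ and $\gamma$ is positive and locally Lipschitz continuous in $N$. A measurable $\gamma:\Omega\to[0,\infty]$ is \emph{admissible} if $D\subset\Omega$ and every point of $\partial D^\bullet$ has arbitrarily small connected open neighborhoods $N$ of one of the following types:
\begin{enumerate}[(a)]
\item $\gamma$ is regular in $N$.
\item A Lipschitz hypersurface divides $N$ into two domains $N_1$ and $N_2$, where $\gamma\equiv0$ or $\gamma\equiv\infty$ in $N_1$, and $\gamma$ is regular in $N_2$.
\end{enumerate}
\end{definition}

Nothing is assumed about the sign or size of $\gamma-\gamma_0$, the smoothness of $\partial D$, or the values of $\gamma$ deeper inside $D^\bullet$.

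\begin{theorem}\label{thm:main}
Let $d=2$ and $\gamma_0\in L^\infty_+(\Omega)$, or let $d\geq3$ and $\gamma_0$ be constant. If $\gamma$ is admissible and $C\in\mathcal A$, then
\[
D\subseteq C\qquad\text{if and only if}\qquad\Lambda_0(C)\geq\Lambda(\gamma)\geq\Lambda_\infty(C).
\]
Consequently, $D^\bullet$ is the intersection of all $C\in\mathcal A$ that pass the test.
\end{theorem}

This rests on two local uniqueness theorems.

\begin{theorem}\label{thm:plane}
Let $d=2$, and let $U\subseteq\ol\Omega$ be a relatively open connected set that meets $\Gamma$. Let $\gamma:\Omega\to[0,\infty]$ be measurable and regular in $U\cap\Omega$. If \eqref{eq:bound} holds with $C=\Omega\setminus U$, then $\gamma=\gamma_0$ almost everywhere in $U\cap\Omega$.
\end{theorem}

\begin{theorem}\label{thm:space}
Let $d\geq3$, let $\gamma_0$ be constant, let $D\subset\Omega$, and suppose that \eqref{eq:bound} holds for some $C\in\mathcal A$. Let $U\subseteq\ol\Omega\setminus C$ be a relatively open connected set containing $\partial\Omega$. If $\gamma$ is regular in $U\cap\Omega$, then $\gamma=\gamma_0$ there.
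\end{theorem}

In the plane the perturbation may reach $\partial\Omega$, and a linearized test is available. Recall that the Fr\'echet derivative of $\Lambda$ satisfies $\inner{D\!\Lambda(\gamma_0;\chi_C)f,f}=-\int_C|\nabla u_f|^2$.

\begin{corollary}\label{cor}
Let $d=2$ and $\gamma,\gamma_0\in L^\infty_+(\Omega)$.
\begin{enumerate}[(i)]
\item If $\Lambda(\gamma)=\Lambda(\gamma_0)$, then $\gamma=\gamma_0$.
\item Let $C\subset\ol\Omega$ be closed, and let every component of $\ol\Omega\setminus C$ meet $\Gamma$. Then $D\subseteq C$ if and only if, for some $\alpha>0$,
\[
\Lambda(\gamma_0)-\alpha D\!\Lambda(\gamma_0;\chi_C)\geq\Lambda(\gamma)\geq\Lambda(\gamma_0)+\alpha D\!\Lambda(\gamma_0;\chi_C).
\]
\end{enumerate}
\end{corollary}

\subsection{Additional remarks on the main results}
\begin{enumerate}[(i)]
\item For $d=2$, every conductivity in \cite[Theorem~3.7]{CDGH} is admissible. So is every $\gamma\in L^\infty_+(\Omega)$ that equals $\gamma_0$ near $\partial\Omega$.
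\item In any dimension, let $\gamma_0=1$ and let $\gamma=1+\frac12e^{-1/t}\sin(1/t)$ in a ball compactly contained in $\Omega$, where $t$ is the distance to its boundary. Put $\gamma=1$ elsewhere. This $\gamma$ is admissible, but it violates the definiteness conditions of \cite{HU,CDGH,GH} at every point of $\partial D$.
\item The planar statement does not extend to $d\geq3$. The preprints \cite[Theorem~1.1]{OA2} and \cite[Theorem~1.2]{CJLT} construct distinct $\gamma,\gamma_0\in L^\infty_+$ on a ball that equal $1$ near the boundary and have the same boundary map. For such a pair every $C$ passes the test. Our proofs do not use these examples.
\item For $d\geq3$ we do not settle the case of a nonconstant background with the unique continuation property, nor that of a merely bounded perturbation of a constant. In these dimensions Theorem~\ref{thm:main} complements \cite[Theorem~3.7]{CDGH} and does not contain it.
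\end{enumerate}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}\label{sec:mono}

We use one geometric fact. If $Z\subset\Omega$ is compact and a closed ball $B$ lies in the unbounded component of $\R^d\setminus Z$, then some $C'\in\mathcal A$ contains $Z$ and misses $B$. To get $C'$, take a small smooth neighborhood of $Z$ and fill its holes. Hence the last claim of Theorem~\ref{thm:main} follows from the first. The direction ``$\Rightarrow$'' is \eqref{eq:mono}.

\subsubsection*{Proof of ``$\Leftarrow$''}
Suppose that $C$ passes the test and $D\not\subseteq C$. Let $U_0$ be the component of $\ol\Omega\setminus(C\cup D)$ containing $\partial\Omega$. As $\ol\Omega\setminus C$ is connected, there is a point $x\in\ol{U_0}\cap(D\setminus C)$, and it lies on $\partial D^\bullet$. Choose a neighborhood $N\subset\Omega\setminus C$ of $x$ as in Definition~\ref{def:adm}.

In case (a), apply Lemma~\ref{lem:bound} and Theorem~\ref{thm:plane} or~\ref{thm:space} with $U=U_0\cup N$. This gives $\gamma=\gamma_0$ in $N$, contradicting $x\in D$.

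In case (b), $U_0$ meets $N_2$, and the same argument with $U=U_0\cup N_2$ gives $\gamma=\gamma_0$ in $N_2$. Assume first that $\gamma\equiv0$ in $N_1$. Take a closed ball $B\subset N_1$ and a set $C'\in\mathcal A$ that contains $(C\cup D)\setminus N$ and misses $B$. Take also $0\neq\phi\in C_c^\infty(B^\circ)$ with $0\leq\phi\leq\frac12$. Put $\gamma'=\gamma$ in $C'$ and $\gamma'=(1-\phi)\gamma_0$ outside $C'$. Then $\gamma\leq\gamma'$ and $C\subseteq C'$, so
\[
\Lambda_\infty(C')\leq\Lambda(\gamma')\leq\Lambda(\gamma)\leq\Lambda_0(C)\leq\Lambda_0(C').
\]
Thus $C'$ passes the test for $\gamma'$, which is regular outside $C'$. The local theorems give $\phi=0$, a contradiction. If $\gamma\equiv\infty$ in $N_1$, use $(1+\phi)\gamma_0$, reverse the inequalities, and exchange $\Lambda_0$ and $\Lambda_\infty$.\hfill$\square$

\subsubsection*{Proof of Corollary~\ref{cor}}
For (i), use Theorem~\ref{thm:plane} with $U=\ol\Omega$. For ``$\Leftarrow$'' in (ii), apply it to each component of $\ol\Omega\setminus C$. The converse follows from the standard inequalities \cite[Lemma~5.1]{CDGH}
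\[
\int_\Omega\frac{\gamma_0}{\gamma}(\gamma-\gamma_0)|\nabla u_f|^2\leq q_{\gamma_0}(f)-q_\gamma(f)\leq\int_\Omega(\gamma-\gamma_0)|\nabla u_f|^2.\tag*{$\square$}
\]

\section{Proof of Theorem~\ref{thm:plane}}\label{sec:plane}

Identify $\R^2$ with $\C$. Let $B_r=\{|z|<r\}$, $\D=B_1$ and $\T=\partial\D$. Put $F^\dagger(z)=\ol{F(\bar z)}$, and call $F$ \emph{symmetric} if $F^\dagger=F$. Symmetry of sets, and parity of real functions, refer to reflection in the real axis.

\subsection{The Beltrami equation}
For measurable $\nu$ with $|\nu|\leq\kappa<1$, write
\[
L_\nu F:=\db F-\nu\,\ol{\partial F}.
\]
If $\mu=(1-\sigma)/(1+\sigma)$, then $L_\mu(u+iv)=0$ means $\nabla v=\sigma J\nabla u$, where $J$ is the rotation by $\pi/2$. In that case $\nabla\cdot(\sigma\nabla u)=0$ and $\nabla\cdot(\sigma^{-1}\nabla v)=0$, and $v$ is called the conjugate of $u$.

The $H^1_{\rm loc}$ solutions of $L_\nu F=0$ form a real vector space. Nonconstant solutions are quasiregular, that is, holomorphic functions of a quasiconformal map \cite{AIM}. They therefore obey unique continuation, the maximum and argument principles, and the theorems of Montel and Hurwitz, and $\partial F\neq0$ almost everywhere. They also satisfy interior $W^{1,p}$ estimates for $p>2$ close to $2$.

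The same factorization, with Mori's distortion theorem, gives two estimates whose constants depend only on $\kappa$ and the disc $B$. The first comes from Hadamard's three-circles theorem and the interior estimates. The second comes from the Beurling--Nevanlinna theorem \cite[Section~4.5]{Ran}.
\begin{enumerate}[(Q1)]
\item If $L_\nu F=0$ in $4B$, then $\norm{\nabla F}_{L^2(2B)}\leq K\norm{\nabla F}_{L^2(B)}^\theta\norm{\nabla F}_{L^2(4B)}^{1-\theta}$ for some $\theta\in(0,1)$.
\item Let $L_\nu F=0$ and $|F|\leq M$ in $B$, and let $|F|\leq\epsilon\leq M$ on one radius of $B$. Then $|F(z)|\leq\epsilon^{\theta(z)}M^{1-\theta(z)}$, where $\theta(z)\to1$ as $z$ tends to the center.
\end{enumerate}

\begin{lemma}[Runge approximation]\label{lem:runge}
Let $\kappa<1$ and let $p>2$ be close enough to $2$. Let $X,Y\subset B_2$ be disjoint compact sets with $\C\setminus X$ connected. There are $K,a>0$ such that, whenever $|\nu|\leq\kappa$, $s\in L^p(Y)$ and $0<\epsilon<1$, the equation $L_\nu w=s$ has a solution in $B_2$ with
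\[
\norm{w}_{L^\infty(X)}+\norm{\nabla w}_{L^2(X)}\leq\epsilon\norm s_{L^p},\qquad\norm w_{W^{1,p}(B_2)}\leq K\epsilon^{-a}\norm s_{L^p}.
\]
If $\nu$, $s$ and $X$ are symmetric, then $w$ can be chosen symmetric.
\end{lemma}
\begin{proof}
Extend $\nu$ by zero, and let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. For $h\in L^2(B_5)$ solve $\rho-\nu\ol{\mathcal S\rho}=h$ and put $\mathcal Gh=\mathcal C\rho$. Then $L_\nu\mathcal Gh=h$. The maps $\mathcal G:L^2(B_5)\to H^1(B_5)$ and $\mathcal G:L^p(B_5)\to W^{1,p}(B_5)$ are bounded uniformly in $\nu$.

Choose a compact neighborhood $X'\subset B_2\setminus Y$ of $X$ with connected complement, and a disc $Y_0\Subset B_5\setminus\ol{B_3}$. Regard $\mathcal G$ as a map into $L^2(X')$, and let $y=\mathcal G^*\psi$, using real inner products. For $\phi\in C_c^\infty(B_5\setminus X')$ we have $\mathcal GL_\nu\phi=\phi$, and so $\re\int\bar y\,L_\nu\phi=0$. Using both $\phi$ and $i\phi$, we see that $\bar y\,dz+\bar\nu y\,d\bar z$ is closed in $B_5\setminus X'$. Locally, therefore, $\bar y=\partial V$ with $L_{\bar\nu}V=0$. Applying (Q1) along chains of discs, and then Young's inequality, gives
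\[
\norm y_{L^2(Y)}\leq\epsilon\norm\psi_{L^2(X')}+K\epsilon^{-a}\norm y_{L^2(Y_0)}.
\]

Let $\norm s_{L^2}=1$. The right-hand side is the support function, evaluated at $\psi$, of the closed convex set
\[
\{e+\mathcal Gh:\ \norm e_{L^2(X')}\leq\epsilon,\ \norm h_{L^2(Y_0)}\leq K\epsilon^{-a}\}.
\]
The left-hand side bounds the inner product of $\mathcal Gs$ with $\psi$, so $\mathcal Gs$ belongs to this set. Put $w=\mathcal G(s-h)$. Interior estimates in $X'$ for $w$, and in $B_3$ for $\mathcal Gh$, give the claim after rescaling $\epsilon$. In the symmetric case use $(w+w^\dagger)/2$.
\end{proof}

\subsection{Reduction to the disc}\label{sec:disc}
Choose an arc $\Gamma'$ whose closure lies in $\Gamma\cap U$. Let $\Phi$ map $\Omega$ conformally onto the upper half of $\D$ and take $\Gamma'$ onto the upper half of $\T$. We transport each conductivity by $\Phi$, extend it evenly to $\D$ and by $1$ outside $\D$, and keep its name. Let $Z$ be the union of $\Phi(\ol\Omega\setminus U)$ and its mirror image. It is a compact subset of $\D$ with connected complement. Put $O=B_2\setminus Z$ and $A=B_2\setminus\ol\D$.

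Let $\mathcal T$ be the space of real odd functions in $H^{1/2}(\T)$. For $\sigma\in L^\infty_+(\Omega)$ and $g\in\mathcal T$, let $v_g^\sigma$ solve $\nabla\cdot(\sigma^{-1}\nabla v)=0$ in $\D$ with trace $g$, and put
\[
Q_\sigma(g,h)=\int_\D\sigma^{-1}\nabla v_g^\sigma\cdot\nabla v_h^\sigma .
\]
Suppose that $\psi\in C^\infty(\ol\Omega)$ vanishes near $\partial\Omega\setminus\Gamma'$. Its tangential derivative $f$ belongs to $L^2_\diamond(\Gamma)$, and $u_f^\sigma$ has a conjugate with boundary values $\psi$. If $g$ is the trace of the odd extension of $\psi\circ\Phi^{-1}$, conformal invariance gives
\begin{equation}\label{eq:conj}
Q_\sigma(g,g)=2q_\sigma(f),\qquad\int_Z|\nabla v_g^\sigma|^2=2\int_{\Omega\setminus U}\sigma^2|\nabla u_f^\sigma|^2.
\end{equation}
Such $g$ are dense in $\mathcal T$. Indeed, odd smooth functions vanishing near the real axis are dense in the odd part of $H^1(\D)$, and their pullbacks can be approximated in $H^1(\Omega)$ by such $\psi$.

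Next put $\gamma_{m,n}=\min\{\max\{\gamma,1/m\},n\}$, with $m$ and $n$ so large that $\gamma_{m,n}=\gamma$ in $U$. Then
\[
\lim_{m\to\infty}\lim_{n\to\infty}q_{\gamma_{m,n}}(f)=q_\gamma(f).
\]
For the inner limit, take a weak $H^1$ limit of the maximizers in \eqref{eq:q}, and use lower semicontinuity and monotone convergence. The outer limit is an interchange of two suprema.

The forms $Q_{\gamma_{m,n}}$ are uniformly bounded on $\mathcal T$, by Dirichlet's principle with extensions supported outside $Z$. Hence a diagonal sequence, which we call $(\gamma_n)_{n\geq1}$, has forms converging pointwise to a bounded form $Q\geq0$. By \eqref{eq:bound}, \eqref{eq:conj} and density,
\[
|Q(g,g)-Q_{\gamma_0}(g,g)|\leq K\norm{\nabla v_g^{\gamma_0}}_{L^2(Z)}^2 .
\]
The Riesz representation theorem gives a bounded operator $\mathcal N$ on $L^2(Z;\R^2)$, with range in the closure of these gradients, such that
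\begin{equation}\label{eq:N}
Q(g,h)-Q_{\gamma_0}(g,h)=\int_Z\mathcal N\nabla v_g^{\gamma_0}\cdot\nabla v_h^{\gamma_0}.
\end{equation}
Let $\mu_n=(1-\gamma_n)/(1+\gamma_n)$ for $n\geq0$. Then $\mu_n=\mu_1$ in $O$ for $n\geq1$. We must prove that $\mu_1=\mu_0$ in $O$.

\begin{proposition}\label{prop:model}
There is a real-linear operator $S$ on $H^1(B_2;\C)$ such that $SF$ is symmetric, $L_{\mu_0}SF=0$ in $O$, and $\norm{SF}_{H^1(B_2)}\leq K\norm{\nabla F}_{L^2(Z)}$, with the following property. Let $F$ be a symmetric solution of $L_{\mu_0}F=0$ in $B_2$, and put $F^*=F+SF$. Then $F^*|_A$ extends uniquely to a solution $F^\sharp$ of $L_{\mu_1}F^\sharp=0$ in $O$, and:
\begin{enumerate}[(i)]
\item $|F^\sharp|\leq K\norm F_{H^1(B_2)}$ in $O\cap B_{3/2}$.
\item If $F^*$ is nonvanishing with winding number zero on $\partial B_{3/2}$, then $F^\sharp$ has no zeros in $O\cap B_{3/2}$.
\end{enumerate}
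\end{proposition}
\begin{proof}
Let $H$ be the real odd part of $H_0^1(B_2)$, with inner product $(s,\phi)=\int\gamma_0^{-1}\nabla s\cdot\nabla\phi$. Let $H'$ be the orthogonal complement in $H$ of the odd part of $H^1_0(\D)$. Below, $Q$ is applied to traces on $\T$. For $v=\im F$, define $t\in H'$ and $s\in H$ by
\begin{align*}
Q(t,\phi)+\int_A\nabla t\cdot\nabla\phi&=-\int_Z\mathcal N\nabla v\cdot\nabla\phi,&&\phi\in H',\\
(s,\phi)&=-\int_Z\mathcal N\nabla(v+t)\cdot\nabla\phi,&&\phi\in H.
\end{align*}
The first form is coercive on $H'$ since $Q\geq0$. By \eqref{eq:N}, $s-t$ is orthogonal to $H'$, so $s=t$ in $A$. By symmetry the field $\gamma_0^{-1}\nabla s+\chi_Z\mathcal N\nabla(v+t)$ is divergence free in $B_2$. It therefore equals $J\nabla\tilde s$ for an even mean-free $\tilde s$. Define $SF=\tilde s+is$.

Now let $F$ be a symmetric solution and put $\hat v=v+t$. Then $\hat v=\im F^*$ in $A$. By \eqref{eq:N} and the equation for $t$,
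\[
Q(\hat v,\phi)+\int_A\nabla\hat v\cdot\nabla\phi=0
\]
for $\phi\in H'$, and hence for all $\phi\in H$. Let $v_n\in v+H$ solve $\nabla\cdot(\gamma_n^{-1}\nabla v_n)=0$ in $B_2$. It satisfies the same identity with $Q_{\gamma_n}$ in place of $Q$. So $e_n=v_n-\hat v$ obeys
\[
Q_{\gamma_n}(e_n,e_n)+\int_A|\nabla e_n|^2=(Q-Q_{\gamma_n})(\hat v,e_n).
\]
On a fixed annulus containing $\T$, the $v_n$ are bounded in $H^1$ and solve one equation. By the Caccioppoli inequality and Rellich's theorem, the traces of $e_n$ lie in a compact subset of $\mathcal T$. Thus the right-hand side tends to zero.

Complete $v_n$ to a solution $F_n=u_n+iv_n$ of $L_{\mu_n}F_n=0$ in $B_2$. With suitable additive constants, $F_n\to F^*$ locally uniformly in $A$. By the maximum principle, normality in $O$ and unique continuation, $F_n$ converges locally uniformly in $O$. The limit is $F^\sharp$, and (i) follows. In (ii), the argument principle shows that $F_n$ has no zeros in $B_{3/2}$ for large $n$, and Hurwitz's theorem applies.
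\end{proof}

\subsection{Transfer of local solutions}
The set $O^+=O\cap\{\im z>0\}$ is connected. Let $W$ be the component of $O^+\setminus\supp(\mu_1-\mu_0)$ that contains $A\cap O^+$. Unique continuation gives $F^\sharp=F^*$ in $W$.

Suppose that $W\neq O^+$. Then some disc in $W$ has a boundary point $z_0\in O^+\cap\supp(\mu_1-\mu_0)$. Fix a disc $B$ centered at $z_0$, so small that $3\ol B\subset O^+\cap B_{3/2}$ and one radius of $B$ lies in $\ol W$. We will show that $\mu_1=\mu_0$ near $z_0$, which is a contradiction.

\begin{lemma}\label{lem:transfer}
There is a disc $B'\subset B$ centered at $z_0$ with the following property. For each bounded solution of $L_{\mu_0}G=0$ in $B$, there is a unique solution $TG$ of $L_{\mu_1}TG=0$ in $B'$ that equals $G$ in $W\cap B'$. The map $T$ is real-linear, and $\sup_{B'}|TG|\leq K\sup_B|G|$.
\end{lemma}
\begin{proof}
Uniqueness and linearity follow from unique continuation. Let $|G|\leq1$, and take $\chi\in C_c^\infty(B)$ equal to $1$ on $\frac34B$. Put $\tilde G=\chi G+(\chi G)^\dagger$. Apply Lemma~\ref{lem:runge} with $s=L_{\mu_0}\tilde G$ and $\epsilon=2^{-m}$, taking for $X$ the union of $Z$, $\frac12\ol B$ and the mirror image of $\frac12\ol B$. Subtracting the resulting function from $\tilde G$ gives symmetric solutions $G_m$ in $B_2$ with
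\[
\sup_{\frac12B}|G_m-G|+\norm{\nabla G_m}_{L^2(Z)}\leq K2^{-m},\qquad\norm{G_m}_{H^1(B_2)}\leq K2^{am}.
\]
Hence $|G_m^*-G|\leq K2^{-m}$ in $\frac12B$.

The difference $G_{m+1}^\sharp-G_m^\sharp$ is thus $O(2^{-m})$ on a radius of $\frac12B$, and it is $O(2^{am})$ in $\frac12B$. By (Q2) it is $O(2^{-m/2})$ in a disc $B'$ independent of $G$. Put $TG=\lim G_m^\sharp$.
\end{proof}

Note that $T$ fixes constants, and that $F^\sharp=T(F^*|_B)$ in $B'$.

\subsection{The transfer creates no zeros}

\begin{lemma}\label{lem:zero}
Let $G_1,G_2$ solve $L_{\mu_0}G=0$ in $\C$, with $\im(\ol{G_1}G_2)>0$ everywhere. Then $TG_1$ has no zeros in $B'$.
\end{lemma}
\begin{proof}
We approximate $G_1$ on $B$ by functions $F^*$ to which Proposition~\ref{prop:model}(ii) applies. To ensure this, we look for them in a form that cannot vanish.

\emph{Step 1: a change of unknown.} Write
\[
G_1\re\xi+G_2\im\xi=e^{a(z)}\big(\xi+b(z)\bar\xi\big),\qquad\xi\in\C,
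\]
where $a,b\in W^{1,p}_{\rm loc}$ and $|b|<1$. Take $\chi_1\in C_c^\infty(3B;[0,1])$ equal to $1$ on $2B$. In the upper half-plane put $P(z)\xi=e^{\chi_1a}(\xi+\chi_1b\,\bar\xi)$, and extend $P$ by $P(\bar z)\bar\xi=\ol{P(z)\xi}$.

Let $E=\exp\Theta$, where $\Theta(w)$ is obtained from $w$ by adding $\log(1+w)-w$ times a radial cutoff at a small scale. We can arrange that the differential of $\Theta$ is within $\frac12$ of the identity, and that $E(w)=1+w$ for $|w|\leq\eta_0$, with some $\eta_0>0$. Then $E^\dagger=E$, and
\[
\Pi(z,w):=P(z)E(w)
\]
never vanishes. Its differential in $w$ is $\xi\mapsto\alpha\xi+\beta\bar\xi$, where $\sup|\beta/\alpha|<1$ and $|E(w)|\leq K|\alpha|$. For $w\in W^{1,p}(B_2)$ the chain rule gives
\begin{equation}\label{eq:chain}
L_{\mu_0}\big[\Pi(z,w(z))\big]=(\alpha-\mu_0\bar\beta)\big(L_{\nu(z,w)}w-s(z,w)\big),
\end{equation}
where
\[
\nu(z,w)=\frac{\mu_0\bar\alpha-\beta}{\alpha-\mu_0\bar\beta},\qquad s(z,w)=-\frac{\big(L_{\mu_0}\Pi(\cdot,w)\big)(z)}{\alpha-\mu_0\bar\beta}.
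\]
The identity
\[
|\alpha-\mu_0\bar\beta|^2-|\mu_0\bar\alpha-\beta|^2=(1-\mu_0^2)(|\alpha|^2-|\beta|^2)
\]
shows that $|\nu|\leq\kappa<1$ for all $z$ and $w$. Also $|s|\leq K|\nabla P|$ for all $w$. Finally, $s$ vanishes outside $3\ol B\setminus2B$ and its mirror image, because elsewhere $P(\cdot)\xi$ is a solution. We fix $p>2$ suitable for this $\kappa$.

\emph{Step 2: a fixed point.} Choose a symmetric compact neighborhood $Z'\subset\D$ of $Z$ that has connected complement and misses $3\ol B$. Let $\chi$ be an even smooth function that equals $0$ near $Z$ and $1$ outside $Z'$. Put $\mathcal Mw=L_{\mu_0}(\chi Sw)$. This function is supported in $\supp\nabla\chi\subset Z'\setminus Z$, and
\[
\norm{\mathcal Mw}_{L^p}\leq K_0\norm{\nabla w}_{L^2(Z)}
\]
for some $K_0\geq1$. Let $X$ be the union of $Z'$, $\ol B$ and the mirror image of $\ol B$. Given $0<\eta\leq\eta_0$, let $\mathcal K$ be the set of symmetric $w$ with
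\[
\norm w_{W^{1,p}(B_2)}\leq M,\qquad\norm{\nabla w}_{L^2(Z)}\leq\rho,\qquad\norm w_{L^\infty(X)}\leq\eta .
\]
We claim that $\rho$ and $M$ can be chosen so that, for every $w\in\mathcal K$, some $w'\in\mathcal K$ solves
\begin{equation}\label{eq:frozen}
L_{\nu(z,w)}w'=\mathcal Mw+s(z,w).
\end{equation}

Lemma~\ref{lem:runge}, with the set $Z$ and $\epsilon=1/(2K_0)$, gives a solution $w_1$ for the source $\mathcal Mw$ such that
\[
\norm{\nabla w_1}_{L^2(Z)}\leq\rho/2,\qquad\norm{w_1}_{W^{1,p}}+\norm{w_1}_{L^\infty}\leq K_1\rho .
\]
Here $K_1$ is independent of $w$, $\rho$ and $M$. Fix $\rho=\eta/(K_1+1)$. The same lemma, with the set $X$, gives a solution $w_2$ for the source $s(z,w)$ such that
\[
\norm{w_2}_{L^\infty(X)}+\norm{\nabla w_2}_{L^2(X)}\leq\rho/2,\qquad\norm{w_2}_{W^{1,p}}\leq K_2 .
\]
Here $K_2$ is independent of $w$ and $M$. The claim follows with $w'=w_1+w_2$ and $M=K_1\rho+K_2$.

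The set $\mathcal K$ is convex, weakly compact and weakly metrizable. For each $w\in\mathcal K$, the solutions $w'\in\mathcal K$ of \eqref{eq:frozen} form a nonempty convex set. This correspondence has a weakly closed graph. Indeed, weak convergence in $\mathcal K$ implies uniform convergence, so $\nu(z,w)$ converges boundedly almost everywhere and $s(z,w)$ converges in $L^p$, while $\mathcal M$ is bounded and linear. The Kakutani--Fan--Glicksberg theorem \cite{Gli} gives a fixed point $w$.

\emph{Step 3: conclusion.} Put $\tilde F=\Pi(z,w(z))$. On $Z'$ we have $\tilde F=1+w$, $\alpha=1$ and $\beta=0$. So \eqref{eq:chain} gives $L_{\mu_0}\tilde F=\mathcal Mw$, and $F=\tilde F-\chi Sw$ is a symmetric solution in $B_2$. Since $\nabla F=\nabla w$ on $Z$, we have $SF=Sw$. Thus $F^*=\tilde F$ outside $Z'$.

As $\tilde F$ is continuous and nonvanishing in $B_2$, its winding number on $\partial B_{3/2}$ is zero. Hence $T(F^*|_B)=F^\sharp$ has no zeros in $B'$. On $B$ we have $|F^*-G_1|=|Pw|\leq K\eta$. Letting $\eta\to0$, we see that $TG_1$ is a uniform limit of solutions without zeros. It equals $G_1\neq0$ in $W\cap B'$, so Hurwitz's theorem finishes the proof.
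\end{proof}

\subsection{Completing the proof}
We need the following results from \cite[Sections~4--8]{AP}; see also \cite[Chapter~18]{AIM}. Let $\mu$ be real and supported in $\ol\D$, with $\norm\mu_{L^\infty}<1$. For each $k\in\C$ there is a unique solution of $L_\mu f_\mu(\cdot,k)=0$ of the form $f_\mu(z,k)=e^{ikz}(1+O(1/z))$. Put $u_\mu=\re f_\mu+i\im f_{-\mu}$.
\begin{enumerate}[({A}1)]
\item $\re(f_\mu/f_{-\mu})>0$.
\item $f_\mu=e^{\lambda_\mu}$, where $\lambda_\mu$ is continuous on $\C^2$ and $\lambda_\mu(z,0)=0$. For $k\neq0$, the map $\lambda_\mu(\cdot,k)$ is a quasiconformal homeomorphism of $\C$. As $k\to\infty$, $\lambda_\mu(z,k)=ikz+o(|k|)$ uniformly in $z$.
\item $\partial_{\bar k}u_\mu=-i\tau_\mu(k)\ol{u_\mu}$,$\ $ where $|\tau_\mu|\leq1$ and $\tau_{-\mu}=-\tau_\mu$.
\item $u_\mu=e^{\delta_\mu}$, where $\delta_\mu$ is continuous on $\C^2$ and $\delta_\mu(z,0)=0$. The difference $\delta_\mu(z,k)-ikz$ is bounded in $z$ for fixed $k$, and it is $o(|k|)$ for fixed $z$.
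\end{enumerate}

Call a continuous function \emph{positively winding} if its winding number is nonnegative on the boundary of every closed disc in its domain, whenever it does not vanish on that boundary.

\begin{lemma}\label{lem:wind}
Let $h\in W^{1,p}_{\rm loc}$ with $p>2$. Suppose that, for all $a,c\in\C$, the function $h(z)-az-c$ is a locally uniform limit of positively winding functions. Then $h$ is holomorphic.
\end{lemma}
\begin{proof}
The function $h$ is differentiable almost everywhere. Suppose that $\db h(z_1)\neq0$ at a point of differentiability. For suitable $a$ and $c$,
\[
h(z)-az-c=\db h(z_1)\ol{(z-z_1)}+o(|z-z_1|).
\]
This has winding number $-1$ on a small circle, and so do its uniform approximations. That is impossible.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $Y:\C\to\C\setminus\{0\}$ be continuous, with $Y(0)=1$ and $|Y(k)|\leq Ke^{K|k|}$. If $\partial_{\bar k}Y=-i\tau_\mu\ol Y$ in the sense of distributions, then $Y=u_\mu(\zeta,\cdot)$ for some $\zeta\in\C$.
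\end{lemma}
\begin{proof}
Write $Y=e^\delta$ with $\delta(0)=0$. Then $\db\delta=-i\tau_\mu e^{-2i\im\delta}$. For $w\in\C$ and $c\in\R+2\pi i\mathbb Z$, the function $g=\delta-\delta_\mu(w,\cdot)-c$ therefore satisfies $|\db g|\leq2|g|$. On each disc, $g$ is thus a holomorphic function times the exponential of a continuous one. So $g$ is positively winding, and its winding numbers count its zeros.

For $R\geq1$, the functions $\delta(Rk)/R$ vanish at $0$, have $\db$-derivative bounded by $1$, and have real part at most $K(1+|k|)$. Subtract a Cauchy transform on each disc and apply the Borel--Carath\'eodory inequality. This bounds them in $W^{1,4}_{\rm loc}$. Along some sequence $R_n\to\infty$ they converge locally uniformly to a function $h$.

By (A4), every function $h(k)-iwk-c'$ with $w,c'\in\C$ is a limit of functions $g(R_nk)/R_n$ of the above type. So $h$ is entire by Lemma~\ref{lem:wind}. Its real part grows at most linearly and $h(0)=0$, so $h(k)=i\zeta k$ for some $\zeta$.

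For $w\neq\zeta$, the function $\delta-\delta_\mu(w,\cdot)$ has winding number one on $|k|=R_n$ for large $n$. Its only zero is therefore $k=0$. For $k\neq0$, the map $\delta_\mu(\cdot,k)$ is onto, by (A4) and Brouwer's theorem. So $\delta(k)=\delta_\mu(w,k)$ for some $w$, and necessarily $w=\zeta$.
\end{proof}

The functions $f_k=f_{\mu_0}(\cdot,k)$ and $g_k=-if_{-\mu_0}(\cdot,k)$ both solve $L_{\mu_0}G=0$. By (A1) they are linearly independent over $\R$ at every point. Lemma~\ref{lem:zero} applies to each of their nontrivial real combinations. Hence $Tf_k$ and $Tg_k$ are linearly independent at every point of $B'$.

Fix $z\in B'$ and put
\[
Y_+(k)=\re Tf_k(z)+i\re Tg_k(z),\qquad Y_-(k)=i\big(\im Tf_k(z)+i\im Tg_k(z)\big).
\]
By the independence, $Y_\pm\neq0$ and $\re(Y_+/Y_-)\neq0$. Moreover $Y_\pm(0)=1$, and $|Y_\pm|\leq Ke^{K|k|}$ by (A2).

Without $T$, these expressions are $u_{\pm\mu_0}(z,k)$. Writing $k=k_1+ik_2$ and $\tau_{\mu_0}=\tau_1+i\tau_2$, their equations (A3) together amount to
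\[
\partial_{k_1}f_k-\partial_{k_2}g_k=2(\tau_2f_k-\tau_1g_k),\qquad\partial_{k_2}f_k+\partial_{k_1}g_k=-2(\tau_1f_k+\tau_2g_k).
\]
The coefficients are real and independent of $z$. The bounded real-linear map $T$ therefore preserves this system in its weak form, and $\partial_{\bar k}Y_\pm=-i\tau_{\pm\mu_0}\ol{Y_\pm}$.

Lemma~\ref{lem:rigid} gives $Y_\pm=u_{\pm\mu_0}(\zeta_\pm,\cdot)$. The continuous argument of $Y_+/Y_-$ is bounded, so (A4) forces $\zeta_+=\zeta_-=:\zeta(z)$. As $Tf_k(z)=\re Y_++i\im Y_-$, we obtain
\begin{equation}\label{eq:comp}
Tf_k(z)=f_k(\zeta(z)),\qquad z\in B',\ k\in\C.
\end{equation}

The continuous logarithm of $Tf_k(z)$ on $B'\times\C$ that vanishes for $k=0$ is thus $\lambda_{\mu_0}(\zeta(z),k)$. Taking $k=1$ and using (A2), we see that $\zeta(z)=z$ in $W\cap B'$ and that $\zeta$ is quasiregular. For $a\in\C$ and $c\in\R+2\pi i\mathbb Z$, consider
\[
g(z)=\lambda_{\mu_0}(\zeta(z),n)-\lambda_{\mu_1}(z,na)-c .
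\]
The function $e^g-1$ is a nonvanishing continuous multiple of $Tf_n-e^cf_{\mu_1}(\cdot,na)$, which solves $L_{\mu_1}G=0$ because $e^c$ is real. So either $g$ is constant, or its zeros are isolated and have positive index. In both cases $g$ is positively winding.

Divide by $n$ and let $n\to\infty$, with $c/n$ tending to any prescribed limit. By (A2) and Lemma~\ref{lem:wind}, $\zeta$ is holomorphic. Therefore $\zeta(z)=z$ throughout $B'$. Now \eqref{eq:comp} shows that $f_1$ solves both Beltrami equations in $B'$, so $(\mu_1-\mu_0)\ol{\partial f_1}=0$ there. Since $\partial f_1\neq0$ almost everywhere, $\mu_1=\mu_0$ in $B'$. This contradicts the choice of $z_0$.\hfill$\square$

\section{Proof of Theorem~\ref{thm:space}}\label{sec:space}

We may assume that $\gamma_0=1$. Let $W$ be the component of $U\setminus D$ containing $\partial\Omega$, and suppose that $W\neq U$. Then some ball $B_0\subset W\cap\Omega$ has a boundary point $x_0\in U\cap D$. Fix a small ball $B\Subset U\cap\Omega$ centered at $x_0$. We will show that $\gamma=1$ near $x_0$.

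We use propagation of smallness \cite[Theorem~5.1]{ARRV}. Let $G_0\subset G'\Subset G$ be domains, with $G_0$ a ball. If $\nabla\cdot(\gamma\nabla v)=h$ in $G$ and $\gamma$ is Lipschitz and uniformly positive there, then
\begin{equation}\label{eq:small}
\norm v_{L^2(G')}\leq K\big(\norm h_{L^2(G)}+\norm v_{L^2(G_0)}\big)^\theta\big(\norm h_{L^2(G)}+\norm v_{L^2(G)}\big)^{1-\theta}.
\end{equation}
By scaling, one exponent $\theta\in(0,1)$ works for all configurations in $B$ of a given shape.

\subsection{Transfer of local solutions}

\begin{lemma}\label{lem:transfer3}
There is a ball $B'\subset B$ centered at $x_0$ with the following property. Let $g\in H^2(B)$, with $\Delta g$ compactly supported in $W\cap\frac12B$. Then there is a unique $Tg\in H^1(B')$ with $\nabla\cdot(\gamma\nabla Tg)=\Delta g$ in $B'$ and $Tg=g$ in $W\cap B'$. It depends linearly on $g$, and $\norm{Tg}_{H^1(B')}\leq K\norm g_{H^2(B)}$.
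\end{lemma}
\begin{proof}
As in \eqref{eq:N}, there is a bounded symmetric operator $\mathcal N$ on $L^2(C;\R^d)$ with
\[
\inner{(\Lambda(\gamma)-\Lambda(1))f,f'}=\int_C\mathcal N\nabla u_f\cdot\nabla u_{f'} .
\]
For $u\in H^1(\Omega)$, let $Su$ be the mean-free solution of $\int_\Omega\nabla Su\cdot\nabla\phi=\int_C\mathcal N\nabla u\cdot\nabla\phi$ for all $\phi\in H^1(\Omega)$. Up to a constant, $u_f^\gamma-u_f-Su_f$ has vanishing Cauchy data on $\Gamma$. It is therefore constant in $W$.

Let $h\in L^2$ be mean free and compactly supported in $W\cap\Omega$. Let $u$ and $u^\sharp$ be the potentials for the conductivities $1$ and $\gamma$, with interior source $h$ and no boundary current. Reciprocity gives
\[
\inner{f,u^\sharp-u}=\int h\,(u_f^\gamma-u_f)=\int h\,Su_f=\int_C\mathcal N\nabla u_f\cdot\nabla u=\inner{f,Su}.
\]
So, after fixing the constant in $u^\sharp$, we have $u^\sharp=u+Su$ in $W$.

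Let $\norm g_{H^2(B)}=1$, and take $\chi\in C_c^\infty(B)$ equal to $1$ on $\frac34B$. Put $s=\Delta(\chi g)-\Delta g$ and $X=C\cup\frac12\ol B$. Fix a ball $Y_0\Subset(W\cap\Omega)\setminus\ol B$. For $\psi\in L^2(X;\R^d)$, let $y$ solve $\int_\Omega\nabla y\cdot\nabla\phi=\int_X\psi\cdot\nabla\phi$ for all $\phi\in H^1(\Omega)$, with mean zero on $Y_0$. It is harmonic in the connected set $\Omega\setminus X$, so \eqref{eq:small} gives
\[
\norm y_{L^2(B\setminus\frac34B)}\leq\epsilon\norm\psi_{L^2(X)}+K\epsilon^{-a}\norm y_{L^2(Y_0)}.
\]
The duality argument of Lemma~\ref{lem:runge} now gives Neumann solutions of $\Delta w_m=s+h_m$ with
\[
h_m\in L^2(Y_0),\qquad\norm{h_m}_{L^2}\leq K2^{am},\qquad\norm{\nabla w_m}_{L^2(X)}\leq K2^{-m}.
\]
Normalize $w_m$ to have mean zero on $\frac12B$, and put $u_m=\chi g-w_m$. Its source is supported in $W$, and $u_m^\sharp-g$ is $O(2^{-m})$ in $L^2(W\cap\frac12B)$.

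The differences $u_{m+1}^\sharp-u_m^\sharp$ solve the homogeneous equation in $B$ and are $O(2^{am})$ in $L^2(B)$. Apply \eqref{eq:small} successively on $j$ dyadic balls centered at $x_0$, each time with $G_0\subset B_0$. The exponent of the small term becomes $1-(1-\theta)^j$. For a fixed large $j$, the differences are therefore $O(2^{-m/2})$ in $H^1(B')$, for a ball $B'$ independent of $g$. Put $Tg=\lim u_m^\sharp$. Uniqueness and linearity follow from \eqref{eq:small}.
\end{proof}

\subsection{Expansion in harmonic polynomials}
Place the origin on the radius of $B_0$ that ends at $x_0$, at a small distance $\ell$ from $x_0$. Then $\{|x|<\ell\}\subset W$. Put $y=\ell x/|x|^2$ and $y_0=x_0/\ell$. The Kelvin transform $\hat v(y)=|y|^{2-d}v(x)$ turns the conductivity equation into
\begin{equation}\label{eq:kelvin}
\Delta\hat v+\beta\cdot\nabla\hat v+c\hat v=0,\qquad\beta=\nabla_y\log\gamma(x),\quad c=(d-2)\frac{\beta\cdot y}{|y|^2}.
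\end{equation}
Here $\beta=0$ for $|y|>1$, and $|\beta|\leq K\ell$ for $|y|\geq\frac12$, with $K$ independent of $\ell$.

Given an entire harmonic function $H(y)$, let $g$ be its inverse Kelvin transform, multiplied by a cutoff that equals $0$ for $|x|<\ell/4$ and $1$ for $|x|>\ell/2$. Let $\hat TH$ be the Kelvin transform of $Tg$. It solves \eqref{eq:kelvin} on the part of the image of $B'$ where $|y|<2$, and it equals $H$ for $1<|y|<2$. We extend $\hat T$ complex-linearly.

Let $\mathcal H_n$ be the space of real homogeneous harmonic polynomials of degree $n$ in $z\in\R^d$, with the inner product $\inner{p,p'}=p(\partial)p'$. Let $P_j=\partial/\partial z_j$, which lowers the degree, and let $R_j$ be its adjoint. On $\mathcal H_n$ we have $R_jp=z_jp-|z|^2P_jp/(2n+d-2)$. It follows that
\begin{equation}\label{eq:alg}
\begin{gathered}
\sum_j|P_jp|^2=n|p|^2,\qquad\sum_j|R_jp|^2\leq(n+d)|p|^2,\qquad\sum_jR_j^2=0,\\
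P_kR_j=\delta_{jk}+R_jP_k-\frac{2}{2n+d-2}R_kP_j .
\end{gathered}
\end{equation}

On $\Sigma_0=\{\frac12<|y|<\frac32\}$ define $a_n(y)\in\mathcal H_n$ by
\[
\inner{a_n(y),p}=\hat T[p(\cdot-y)](y),\qquad p\in\mathcal H_n.
\]
Then $a_n\in H^2(\Sigma_0)$. For $|y|>1$ we have $a_0=1$, and $a_n=0$ for $n\geq1$. If $H_n(y)\in\mathcal H_n$ are the terms of the Taylor expansion of $H$ at $y$, then
\[
\hat TH=\sum_n\inner{a_n,H_n},\qquad\partial_jH_n=P_jH_{n+1}.
\]
Inserting all harmonic polynomials $H$ in \eqref{eq:kelvin} gives, with $a_{-1}=0$,
\begin{equation}\label{eq:system}
\Delta a_n+2R\cdot\nabla a_{n-1}=-\beta\cdot(\nabla a_n+Ra_{n-1})-ca_n,\qquad n\geq0.
\end{equation}

\begin{lemma}\label{lem:type}
Given $r_0>0$, if $\ell$ is small enough, then $\norm{a_n}_{H^2(\Sigma_0)}\leq Kr_0^n/\sqrt{n!}$ for all $n$.
\end{lemma}
\begin{proof}
In this proof $K$ may depend on $\ell$. Let $H=e^{\zeta\cdot y}$, where $\zeta\in\C^d$ and $\zeta\cdot\zeta=0$, and put $v=Tg-g$. Then $v=0$ in $W\cap B'$, $\norm v_{H^1(B')}\leq Ke^{5|\zeta|}$, and $\nabla\cdot(\gamma\nabla v)=-\nabla\gamma\cdot\nabla g$.

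Given an integer $J$, let $\ell$ be so small that the shells $S_j=\{2^j\ell\leq|x|<2^{j+1}\ell\}$ with $J-1\leq j\leq3J+1$ lie in $B'$ and meet $B_0$ in sets containing balls of comparable size. On these shells the source has norm at most $M=K(1+|\zeta|)\exp(2^{1-J}|\zeta|)$. Put
\[
M_i=M+\max_{|j-2J|\leq i}\norm v_{L^2(S_j)} .
\]
By \eqref{eq:small}, $M_i\leq KM^\theta M_{i+1}^{1-\theta}$ for $i<J$, with $\theta$ independent of $J$ and $\ell$. Given a small $\epsilon>0$, a large $J$ thus yields $M_1\leq Ke^{\epsilon|\zeta|}$ and $2^{-2J}\leq\epsilon$. Hence $\norm v_{H^1(S_{2J})}\leq Ke^{\epsilon|\zeta|}$.

The function $\hat v$ vanishes for $|y|>1$, and it solves \eqref{eq:kelvin} with right-hand side $-(\beta\cdot\zeta+c)e^{\zeta\cdot y}$. Cut it off across the image of $S_{2J}$, where $|y|\leq\epsilon$. Put $\tau=|\zeta|$ and $\phi=-\re\zeta\cdot y/|\zeta|+\epsilon|y|^2$. This weight is strictly convex and has no critical points in $|y|\leq2$. For large $\tau$ and $w\in H^2$ supported in $|y|\leq1$, we therefore have the Carleman estimate \cite[Chapter~8]{Hor}
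\[
\tau^3\norm{e^{\tau\phi}w}_{L^2}^2+\tau\norm{e^{\tau\phi}\nabla w}_{L^2}^2\leq K\norm{e^{\tau\phi}\Delta w}_{L^2}^2 .
\]
Absorbing the lower-order terms and using elliptic regularity, we get
\[
\norm{e^{-\zeta\cdot y}\hat TH}_{H^2(\Sigma_0)}\leq Ke^{4\epsilon|\zeta|}.
\]

Now $e^{-\zeta\cdot y}\hat TH=\sum_na_n(y)(\zeta)$. Cauchy's inequalities bound the $n$th term in $H^2(\Sigma_0)$ by $K(4\epsilon e/n)^n$ when $|\zeta|=1$. By Schur's lemma, the mean of $|p(\zeta)|^2$ over the rotations of such a $\zeta$ is $|p|^2/(n!\dim\mathcal H_n)$ for $p\in\mathcal H_n$. The claim follows when $\epsilon$ is small.
\end{proof}

\subsection{A weighted estimate}
Put $\rho(y)=10(|y+y_0|^2-3)$ and $\Sigma=\{|y|\leq1,\ \rho\geq-1\}\subset\Sigma_0$. On $\Sigma$ we have $\rho\leq10=\rho(y_0)$. For $0<t\leq1$ and a small $r_1>0$, define $\varphi$, $m$ and $r$ by
\[
\rho=2(1-e^{-\varphi/2})+t\varphi,\qquad m=\frac{d\varphi}{d\rho}=\frac1{e^{-\varphi/2}+t},\qquad r=r_1e^{-\varphi}.
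\]
Since $dm/d\rho=m^2(1-tm)/2\geq0$, the following hold on $\Sigma$, uniformly in $t$:
\begin{equation}\label{eq:weight}
m\geq\tfrac13,\qquad\nabla^2\varphi\geq20m,\qquad|\nabla^j\varphi|\leq Km^j\ \ (j\leq3),\qquad rm^2\leq r_1 .
\end{equation}
Moreover, $\varphi\leq0$ where $\rho\leq0$, and $\rho-2\leq t\varphi\leq\rho$ where $\rho\geq0$.

Let $(\vartheta_n)$ be a nonincreasing sequence in $[\frac14,1]$ with $\vartheta_{n-1}\leq(1+\frac1{2n})\vartheta_n$. Put
\[
w_n=n!\,\vartheta_0\cdots\vartheta_{n-1}\,r^{-2n},
\]
and let $(\cdot,\cdot)_n$ and $\norm\cdot_n$ be the inner product and norm of $L^2(w_n\,dy)$. For this inner product the adjoint of $\partial_j$ is $-\delta_j^{(n)}$, where $\delta^{(n)}=\nabla+2n\nabla\varphi$. The adjoint of $\Delta$ is $\Delta_n^*=\delta^{(n)}\cdot\delta^{(n)}$, and $[\partial_j,\delta_k^{(n)}]=2n\,\partial_j\partial_k\varphi$.

Let $b_0=0$, and for $n\geq1$ let $b_n$ be $\mathcal H_n$-valued $H^2$ functions supported in $\Sigma$. Put $[b_n]=|\nabla b_n|+nm|b_n|$ and
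\begin{align*}
\mathcal E_n&=\int w_{n+1}\,rm\,[b_n]^2,\\
\mathcal P_n&=\norm{R\cdot\nabla b_n}_{n+1}^2-\Big(1-\frac1{2n+2}\Big)\norm{\delta^{(n+1)}\cdot Pb_n}_{n+1}^2 .
\end{align*}

\begin{lemma}\label{lem:carleman}
With $K$ depending only on $d$, and $r_1\leq1$,
\begin{equation}\label{eq:pos}
\frac1{2n+d}\norm{\nabla b_n}_{n+1}^2+n^2\int w_{n+1}m|b_n|^2\leq\mathcal P_n,\qquad\mathcal E_n\leq Kr_1\mathcal P_n .
\end{equation}
If $\norm{b_n}_n+\norm{\nabla b_n}_n+\norm{\Delta b_n}_n$ decays exponentially in $n$, then
\begin{equation}\label{eq:carleman}
\sum_{n\geq1}\norm{\Delta b_n+2R\cdot\nabla b_{n-1}}_n^2\geq(4-Kr_1)\sum_{n\geq1}\mathcal P_n .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: positivity.} Write $b=b_n$, $V=Pb$, $\delta=\delta^{(n+1)}$ and $s=2n+d-2$. In this step all integrals and norms carry the weight $w_{n+1}$. By \eqref{eq:alg},
\[
|R\cdot\nabla b|^2=|\nabla b|^2+\sum_{j,k}\inner{\partial_jV_k,\partial_kV_j}-\frac2s|\nabla\cdot V|^2 .
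\]
Put $\mathcal I=2(n+1)\int\nabla^2\varphi(V,V)$, so that $\mathcal I\geq40n^2\int m|b|^2$. Two integrations by parts give each of the identities
\begin{align*}
\sum_{j,k}(\partial_jV_k,\partial_kV_j)&=\norm{\delta\cdot V}^2+\mathcal I,\\
\norm{\nabla\cdot V}^2&=\sum_{j,k}(\delta_kV_j,\delta_jV_k)+\mathcal I,\\
\sum_{j,k}\norm{\delta_kV_j}^2&=\norm{\nabla V}^2-2(n+1)\int\Delta\varphi\,|V|^2 .
\end{align*}
As $\varphi$ is convex, the last two imply $\norm{\nabla\cdot V}^2\leq\norm{\nabla V}^2=n\norm{\nabla b}^2$. Hence
\[
\mathcal P_n=\mathcal X+\frac{\norm{\delta\cdot V}^2}{2n+2}+\mathcal I,\qquad\text{where}\quad\mathcal X:=\norm{\nabla b}^2-\frac2s\norm{\nabla\cdot V}^2\geq\frac{d-2}s\norm{\nabla b}^2 .
\]
This proves the first part of \eqref{eq:pos}.

By \eqref{eq:alg}, the function $\Theta=|\nabla b|^2-|\nabla\cdot V|^2/(n+d-1)$ is nonnegative. It satisfies $\int\Theta\leq\mathcal X+\frac ds\norm{\nabla b}^2\leq4\mathcal X$. Pointwise,
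\[
|\nabla b|^2\leq\Theta+\frac2n|\delta\cdot V|^2+Kn^2m^2|b|^2 .
\]
Multiply by $rm$, and use $rm\leq3r_1$ and $rm^3\leq r_1m$. This proves the second part of \eqref{eq:pos}.

\emph{Step 2: commutators.} The operator $[\Delta_n^*,\Delta]$ is a sum of products of one factor $n\,\partial_j\partial_k\varphi$ and two factors $\partial$ or $\delta^{(n)}$. Integrating by parts once, and using \eqref{eq:weight} and $nw_n\leq4r^2w_{n+1}$, we get
\begin{equation}\label{eq:comm1}
\big|\norm{\Delta b_n}_n^2-\norm{\Delta_n^*b_n}_n^2\big|\leq K\int w_n\,nm^2[b_n]^2\leq K\mathcal E_n .
\end{equation}
For $n\geq2$, with $V=Pb_n$ and $b'=b_{n-1}$,
\begin{align*}
(\Delta b_n,R\cdot\nabla b')_n={}&-(\delta^{(n+1)}\cdot V,\Delta_{n-1}^*b')_n+\sum_j(V_j,[\Delta_n^*,\partial_j]b')_n\\
&+2(\nabla\varphi\cdot V,\Delta_n^*b')_n-(\delta^{(n+1)}\cdot V,(\Delta_n^*-\Delta_{n-1}^*)b')_n .
\end{align*}
Integrate by parts once in the third term. Since $|V|=\sqrt n|b_n|$ and $|\nabla V|=\sqrt n|\nabla b_n|$, each of the last three terms is then bounded by
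\[
K\int w_n\sqrt n\,m\,[b_n][b_{n-1}]\leq K(\mathcal E_n+\mathcal E_{n-1}).
\]
The condition on $(\vartheta_n)$ gives $w_n^2\leq(1-\frac1{2n+2})w_{n+1}w_{n-1}$. Therefore
\begin{equation}\label{eq:comm2}
\begin{aligned}
4(\Delta b_n,R\cdot\nabla b_{n-1})_n\geq{}&-4\Big(1-\frac1{2n+2}\Big)\norm{\delta^{(n+1)}\cdot Pb_n}_{n+1}^2\\
&-\norm{\Delta_{n-1}^*b_{n-1}}_{n-1}^2-K(\mathcal E_n+\mathcal E_{n-1}).
\end{aligned}
\end{equation}
Expand the squares in \eqref{eq:carleman}, insert \eqref{eq:comm2}, and sum over $n$. The claim follows from \eqref{eq:comm1} and \eqref{eq:pos}.
\end{proof}

\subsection{Completing the proof}
Let $\chi$ be a smooth function of $\rho$ that equals $0$ for $\rho\leq-1$ and $1$ for $\rho\geq0$. Put $b_n=\chi a_n$ for $n\geq1$. By \eqref{eq:system},
\begin{equation}\label{eq:cut}
\Delta b_n+2R\cdot\nabla b_{n-1}=-\beta\cdot(\nabla b_n+Rb_{n-1})-cb_n+h_n,\qquad n\geq1.
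\end{equation}
Here $h_n$ consists of terms containing derivatives of $\chi$ and, for $n=1$, the term $-\chi(2R\cdot\nabla a_0+\beta\cdot Ra_0)$.

Fix $r_1$ so that $Kr_1\leq1$ in \eqref{eq:carleman}. Then take $\ell$ so small that Lemma~\ref{lem:type} holds with $r_0=e^{-11}r_1$. Since $\varphi\leq0$ where $\nabla\chi\neq0$, and $\varphi\leq10/t$ on $\Sigma$,
\[
\sum_n\norm{h_n}_n^2\leq Ke^{20/t},
\]
with $K$ independent of $t$ and $(\vartheta_n)$. By \eqref{eq:pos}, the other terms on the right of \eqref{eq:cut} contribute at most $K\ell^2\sum_n\mathcal P_n$, with $K$ independent of $\ell$. They can be absorbed for small $\ell$. Thus
\begin{equation}\label{eq:final}
\sum_{n\geq1}\mathcal P_n\leq Ke^{20/t}
\end{equation}
whenever the decay hypothesis of Lemma~\ref{lem:carleman} holds.

To remove that hypothesis, put
\[
\kappa(t)=\limsup_{n\to\infty}\Big(\int n!\,r^{-2n}\big(|b_n|^2+|\nabla b_n|^2+|\Delta b_n|^2\big)\Big)^{1/n}.
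\]
By Lemma~\ref{lem:type}, $\kappa$ is finite and $\kappa(1)<1$. It is continuous on $(0,1]$, because $\varphi$ depends continuously on $t$ in the uniform norm.

Suppose that $\kappa(t)<4$. For any given $n$, we can choose $(\vartheta_j)$ equal to $1$ for $j\leq n$ and eventually equal to $\frac14$, since $\sum1/j$ diverges. The decay hypothesis then holds, and \eqref{eq:final} gives $\mathcal P_n\leq Ke^{20/t}$ for the weights with $\vartheta\equiv1$. Together with \eqref{eq:pos} and \eqref{eq:cut}, this implies $\kappa(t)\leq1$. So $\kappa$ takes no value in $(1,4)$, and by continuity $\kappa\leq1$ on $(0,1]$.

Consequently, $\mathcal P_n\leq Ke^{20/t}$ for all $t\in(0,1]$ and $n\geq1$, with $\vartheta\equiv1$. Where $\rho>9$ we have $\varphi\geq7/t$, and hence $w_{n+1}\geq e^{28/t}$. Letting $t\to0$ in \eqref{eq:pos} shows that all $a_n$ with $n\geq1$ vanish in a fixed ball around $y_0$.

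In that ball, equation \eqref{eq:system} for $n=1$ reads $2\nabla a_0+\beta a_0=0$. As $|c|\leq K|\beta|$, the equation for $n=0$ then gives $|\Delta a_0|\leq K|\nabla a_0|$. Since $a_0=1$ for $|y|>1$, unique continuation gives $a_0=1$ in the ball, and so $\beta=0$ there. Thus $\gamma=1$ near $x_0$, which contradicts $x_0\in D$.\hfill$\square$

\end{document}
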